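\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{J\"orgens' conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\core}{C_0^\infty(\Omega)}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hV}{\widehat V}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[On J\"orgens' conjecture]{On J\"orgens' conjecture and the stability of essential self-adjointness of Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

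\begin{document}

\begin{abstract}
Let $-\Delta+V$ be bounded below and essentially self-adjoint on $\core$, where $\Omega$ is a domain in $\R^d$. J\"orgens conjectured in 1971 that essential self-adjointness persists when $V$ is replaced by any larger potential in $L^2_{\loc}(\Omega)$. We prove that the conjecture holds in $\Omega$ if and only if either $d=1$, or $\Omega=\R^d$ and $d\le4$. In the punctured plane and in punctured three-space it fails even for smooth nonnegative potentials, which may exceed $|x|^{-2}$ by an arbitrarily slowly growing factor. On the other hand, we prove the conjecture in uniform domains for potentials of inverse-square size that satisfy a Hardy inequality. In this class we characterize essential self-adjointness by a criticality condition involving the positive minimal Green function.\\[2mm]
\noindent 2020 {\em Mathematics Subject Classification.} Primary 35J10; Secondary 35B09, 35J08, 47B25, 81Q10.
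\end{abstract}

\maketitle

\section{Introduction}

The positive minimal Green function of a second-order elliptic operator $L$ on a domain $\Omega$ selects a distinguished realization of $L$. In \cite{P}, Pinchover introduced weighted Lebesgue spaces $L^p(\phi_p)$ on which the Green operator with a weight $W$ is the resolvent of a closed operator $A_p$ that agrees with $-W^{-1}L$ on $\core$. He also proved Liouville theorems in these spaces for those solutions that are eigenfunctions of the Green operator. This leaves the question whether $A_p$ is determined by its values on $\core$, that is, whether a Liouville theorem holds for {\em all} solutions in the dual space. For $L=-\Delta+V$, $W=\mathbf 1$ and $p=2$, the space is $L^2(\Omega)$, the operator $-A_2$ is the Friedrichs extension, and the question is that of essential self-adjointness.

Nonnegativity and subcriticality are preserved when the potential is increased. One expects the same of essential self-adjointness, since a larger potential should make it harder for a particle to reach the boundary.

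\begin{conjecture}
Let $V,\hV\in L^2_{\loc}(\Omega)$ be real, with $V\le\hV$. If $-\Delta+V$ is bounded below and essentially self-adjoint on $\core$, then so is $-\Delta+\hV$.
\end{conjecture}

In the present paper we decide this conjecture for every domain $\Omega\subset\R^d$. Our main result (Theorem~\ref{thm:main}) is that
\begin{quote}
{\em J\"orgens' conjecture holds in $\Omega$ if and only if either $d=1$, or $\Omega=\R^d$ and $d\le 4$.}
\end{quote}

In Section~\ref{sec:pre} we show that essential self-adjointness survives all positive perturbations exactly when the $L^2$-Liouville theorem extends from solutions to nonnegative subsolutions. In Section~\ref{sec:dom} we construct smooth counterexamples in every proper subdomain of $\R^d$, $d\ge2$. Section~\ref{sec:point} gives a second construction, with a single singular point. Its potentials are barely larger than $|x|^{-2}$, are nonnegative if $d=2,3$, and belong to $L^2_{\loc}(\R^d)$ if $d\ge5$. Both constructions use dead ends. A solution has to fill them, and this makes its $L^2$-norm infinite, whereas a larger potential can close them off. Section~\ref{sec:whole} proves the conjecture in the borderline case $\Omega=\R^4$ and completes the classification.

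Finally, in Section~\ref{sec:hardy} we prove the conjecture in uniform domains when $|V|\le C\dist(\cdot,\partial\Omega)^{-2}$ and $-\Delta+V$ satisfies a Hardy inequality. For such operators we obtain a necessary and sufficient condition for essential self-adjointness in terms of the Green function. By Section~\ref{sec:point}, the bound on $V$ cannot be relaxed by any factor tending to infinity at the boundary.

\medskip

The conjecture dates from 1971, and Simon singles it out as an open problem in \cite{S00} and \cite{S19}. For $\Omega=\R^d$ and $V=0$ it is Kato's theorem \cite{K}. The case $d=1$ is due to Kurss \cite{Ku}, and the cases $\Omega=\R^2,\R^3$ are covered by theorems of Povzner--Wienholtz type, see \cite{Sim}. Cycon \cite{Cy} proved the conjecture under an additional hypothesis. Without semiboundedness the statement is known to be false already for $d=1$; see \cite[Appendix to X.1]{RS}. Sufficient conditions for essential self-adjointness in terms of the distance to the boundary can be found in \cite{NN} and the references therein.

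\section{Preliminaries}\label{sec:pre}

\subsection{Schr\"odinger operators and Liouville theorems}
Let $\Omega\subset\R^d$ be a domain. If $\Omega\ne\R^d$, put $\delta(x):=\dist(x,\partial\Omega)$, and let $k$ be the {\em quasihyperbolic distance}, with length element $|\mathrm dx|/\delta(x)$. Closed $k$-balls are compact. We write $\|\cdot\|$ for the $L^2$-norm, and $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

For a real $V\in L^2_{\loc}(\Omega)$ set
$$L_V:=-\Delta+V,\qquad Q_V(\varphi):=\int_\Omega\big(|\nabla\varphi|^2+V\varphi^2\big)\dd x .$$
Inequalities such as $L_V\ge0$, as well as essential self-adjointness, always refer to the domain $\core$. If $L_V+\lambda\ge c>0$, then the following are equivalent \cite[Theorem~X.26]{RS}:
\begin{itemize}
\item $L_V$ is essentially self-adjoint;
\item $(L_V+\lambda)\core$ is dense in $L^2(\Omega)$;
\item $(L_V+\lambda)u=0$ has no nonzero distributional solution in $L^2(\Omega)$.
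\end{itemize}
It suffices to consider real $u$. We denote by $(L_V+\lambda)^{-1}$ the inverse of the Friedrichs extension. It preserves positivity, and on nonnegative data it decreases when $V$ increases.

Suppose that $L_V\ge0$, and that either $V$ is locally bounded or $d\le4$. Then $V$ is locally form bounded with relative bound zero, and the IMS localization formula gives
\begin{equation}\label{eq:ims}
\|\chi u\|_{H^1}^2\le C_\chi\big(Q_V(u)+\|u\|^2\big)
\end{equation}
for $\chi\in\core$ and $u$ in the form domain. Let $u\in H^1_{\loc}(\Omega)$ be a solution, or a nonnegative subsolution, of $(L_V+1)u=0$. Testing with $\eta^2u$, where $\eta$ is Lipschitz with compact support, we get
\begin{equation}\label{eq:cut}
\|\eta u\|^2\le Q_V(\eta u)+\|\eta u\|^2\le\int_\Omega|\nabla\eta|^2u^2\dd x .
\end{equation}
If $V$ is locally bounded, then nonnegative distributional subsolutions are locally bounded and belong to $H^1_{\loc}(\Omega)$. This follows by applying the usual local estimates to their mollifications.

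\subsection{Stability and subsolutions}
\begin{definition}
A semibounded operator $L_V$ is {\em stable} if $L_{\hV}$ is essentially self-adjoint for every $\hV\in L^2_{\loc}(\Omega)$ with $\hV\ge V$. We denote by $\mathcal S(V)$ the set of all nonzero $w\in L^2(\Omega)$ such that $w\ge0$ and $(L_V+1)w\le0$ in the sense of distributions.
\end{definition}

Part (i) of the next result is Kato's argument \cite{K}; see also \cite{BMS}.

\begin{proposition}\label{prop:sub}
Assume that $L_V\ge0$.

(i) If $\mathcal S(V)=\emptyset$, then $L_V$ is stable.

(ii) Suppose that $V$ is continuous and $\mathcal S(V)\neq\emptyset$. Then $\mathcal S(V)$ contains a positive function that lies in $W^{2,p}_{\loc}(\Omega)$ for all $p<\infty$. Moreover, there is a smooth $\hV\ge V$ such that $L_{\hV}$ is not essentially self-adjoint.
\end{proposition}

\begin{proof}
(i) If $0\neq u\in L^2(\Omega)$ solves $(L_{\hV}+1)u=0$, then Kato's inequality gives $\Delta|u|\ge(\hV+1)|u|\ge(V+1)|u|$. Thus $|u|\in\mathcal S(V)$.

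(ii) Let $w\in\mathcal S(V)$. Then $\mu:=-(L_V+1)w$ is a nonnegative measure in $H^{-1}_{\loc}(\Omega)$. Take a locally finite partition of unity $\{\theta_j\}\subset\core$, and nonnegative $\chi_j\in\core$ with locally finite supports such that $\chi_j>0$ on $\supp\theta_j$. By \eqref{eq:ims}, the functions $u_{j,t}:=(L_V+1+t\chi_j)^{-1}(\theta_j\mu)$, $t>0$, are well defined, and
$$Q_V(u_{j,t})+\|u_{j,t}\|^2+t\int\chi_ju_{j,t}^2\dd x=\langle\theta_j\mu,u_{j,t}\rangle .$$
For fixed $j$ they are bounded in the form domain, and every weak limit point as $t\to\infty$ vanishes on $\{\chi_j>0\}$. So the right-hand side tends to $0$, and we can choose $t_j$ with $\|u_{j,t_j}\|\le2^{-j}$. Put
$$\Lambda:=\sum_jt_j\chi_j,\qquad w_1:=w+\sum_j(L_V+1+\Lambda)^{-1}(\theta_j\mu).$$
The $j$th term of the last sum lies between $0$ and $u_{j,t_j}$. Hence $w\le w_1\in L^2(\Omega)$ and $(L_V+1+\Lambda)w_1=\Lambda w$. By elliptic regularity and the strong maximum principle, $w_1$ is positive and lies in $W^{2,p}_{\loc}$ for all $p<\infty$. Also, $(L_V+1)w_1=\Lambda(w-w_1)\le0$.

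Let $w_2:=\sum_j\theta_jv_j$, where $v_j$ is a mollification of $w_1$ near $\supp\theta_j$. Then
$$(L_V+\tfrac12)w_2=\sum_j\theta_j(L_V+\tfrac12)v_j-\sum_j\big(2\nabla\theta_j\cdot\nabla(v_j-w_1)+(v_j-w_1)\Delta\theta_j\big).$$
As the radius of mollification tends to $0$, we have $v_j\to w_1$ in $C^1$ and $(L_V+\frac12)v_j\le-\frac12w_1+o(1)$, uniformly on $\supp\theta_j$. So for small enough radii, $w_2$ is a smooth positive $L^2$-function with $(L_V+\frac12)w_2\le0$. The potential $\hV:=\Delta w_2/w_2-\frac12$ satisfies $\hV\ge V$ and $(L_{\hV}+\frac12)w_2=0$.
\end{proof}

\section{Counterexamples in proper subdomains}\label{sec:dom}

\begin{theorem}\label{thm:dom}
Let $d\ge2$ and $\Omega\ne\R^d$. There are $V,\hV\in C^\infty(\Omega)$ with $V\le\hV$, such that $L_V$ is nonnegative and essentially self-adjoint, while $L_{\hV}$ is not essentially self-adjoint.
\end{theorem}

We first choose a background potential.

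\begin{lemma}\label{lem:cone}
There are $V_0\in C^\infty(\Omega)$ and $\varepsilon>0$ such that $L_{V_0}\ge0$ and $\mathcal S(V_0+\varepsilon\delta^{-2})\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $\Sp$ be the unit sphere. Writing $x=e^{-t}\theta$ with $\theta\in\Sp$, and $u=|x|^{-(d-2)/2}y(t,\theta)$, we have
\begin{equation}\label{eq:cyl}
\begin{gathered}
|x|^{(d+2)/2}L_Vu=-y_{tt}-\Delta_\theta y+Py,\qquad P:=\tfrac{(d-2)^2}4+|x|^2V,\\
\|u\|^2=\iint e^{-2t}y^2\dd t\dd\theta .
\end{gathered}
\end{equation}
We may assume that $0\in\partial\Omega$ and that $\Omega$ contains a ball $B(Re_1,R)$. Let $\Sigma:=\{\theta\in\Sp\mid\theta_1>1/2\}$. Then $\delta(x)\ge|x|/4$ for small $x$ with $\theta\in\Sigma$.

Put $\psi:=e^{n\theta_1}$, and define $V_0$ by $P=\Delta_\theta\psi/\psi$. Then $-\Delta_\theta+P\ge0$ on $\Sp$, so $L_{V_0}\ge0$. If $\chi\in C_0^\infty(\Sigma)$ equals $1$ near $e_1$, then the Rayleigh quotient of $\chi\psi$ is $\int|\nabla\chi|^2\psi^2/\int\chi^2\psi^2$, which tends to $0$ as $n\to\infty$. Fix $n$ so that the principal Dirichlet eigenvalue of $-\Delta_\theta+P$ in $\Sigma$ is at most $1/4$. Let $Y\ge 0$ be the eigenfunction, extended by zero.

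Let $w$ correspond to $y=\sinh\big(\frac34(t-t_0)_+\big)Y(\theta)$, with $t_0$ large. Then $w\in L^2(\Omega)$, and
$$L_{V_0}w\le-\tfrac5{16}|x|^{-2}w\le-\big(1+\tfrac1{64}\delta^{-2}\big)w .\qedhere$$
\end{proof}

We now insert many small traps. Their radii have the critical size known from the homogenization of perforated domains, and the function $z$ below is a variant of the corrector of Cioranescu and Murat \cite{CM}. For media with traps, see also \cite{MK}.

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Let $V_0$ and $\varepsilon$ have the properties in Lemma~\ref{lem:cone}. Let $w_1\in\mathcal S(V_0+\varepsilon\delta^{-2})$ be the positive function given by Proposition~\ref{prop:sub}.

\medskip

{\em Step 1. The potential.} Decompose $\Omega$ into Whitney cubes $Q$, and let $Q^*$ be the union of the cubes that touch $Q$. Fix a smooth $\eta_Q$, supported in the interior of $Q^*$, with $0\le\eta_Q\le1$ and $\eta_Q=1$ on $Q$. For each $Q$ put
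$$q:=\frac\varepsilon{16}\min_Q\delta^{-2},\quad M:=1+\max_Q|V_0|,\quad C_Q:=16\max|\nabla\eta_Q|^2+2\max_{Q^*}|V_0| .$$
Divide $Q$ into equal cubes $K$, called cells, of side $2\ell$. In a cell, let $r$ be the distance to its center, and define $p(r)$ for $0<r\le\ell$ by
$$p(\ell)=0,\qquad p'(r)=\frac qd\big(r-\ell^dr^{1-d}\big).$$
The function $p$ is convex and decreasing, $p'(\ell)=0$, and $\Delta p=q$. Since $d\ge2$, we have $p(0+)=\infty$. Define $\rho$ by $p(\rho)=1$, and set
$$B:=\{r<\rho\},\qquad A:=\{\rho<r<\ell\},\qquad m:=q|A|,\qquad N:=m/|B| .$$
Let $z:=\min\{p,1\}$ for $r<\ell$, and $z:=0$ elsewhere in $K$.

As $\ell\to0$ we have $\rho/\ell\to0$, $N\to\infty$ and $\ell^{-d}\int z^2\to0$, because $p$ is $q\ell^2$ times a fixed function of $r/\ell$. So we can choose $\ell=\ell_Q$ such that $\max_Kw_1\le2\min_Kw_1$ for each cell of $Q$, and
\begin{equation}\label{eq:ell}
\rho\le\frac\ell2,\quad N\ge2,\quad M^2\!\int_K z^2\le m,\quad M^2\ell^2\le q,\quad \ell^2(1+q)C_Q\le1 .
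\end{equation}
Choose $\phi\in C^\infty(\Omega)$ such that in each cell $1\le\phi\le\sqrt N$, with $\phi=1$ outside $B$ and $\phi^2=N$ on $B^-:=\{r<\rho(1-1/N)\}$. Define
$$V:=\frac{\Delta\phi}\phi+\frac{V_0}{\phi^2}\,.$$
Then $V=V_0$ outside the balls $B$. Moreover $L_V\ge0$, since
$$Q_V(\phi v)=\int\big(\phi^2|\nabla v|^2+V_0v^2\big)\dd x\ge Q_{V_0}(v)\ge0\qquad\forall v\in\core .$$

\medskip

{\em Step 2. $\mathcal S(V)\neq\emptyset$.} On each cell put $\tilde w:=w_1-a(2z-z^2)$, where $a:=\max_Kw_1$. The function $2z-z^2$ is $C^{1,1}$, so $\tilde w\in W^{2,2}_{\loc}(\Omega)$. By convexity, $z\le\ell|\nabla z|$ in $A$. Hence, in $A$,
\begin{align*}
(L_{V_0}+1)\tilde w&\le-16qw_1+a\big(2q-2|\nabla z|^2+2M\ell|\nabla z|\big)\\
&\le a\big(-8q+2q+M^2\ell^2/2\big)\le0 .
\end{align*}
We also have $\tilde w=w_1$ for $r\ge\ell$, and $\tilde w\le0$ on $B$. Kato's inequality now gives $(L_{V_0}+1)\tilde w_+\le0$. Since $V=V_0$ on $\{\tilde w>0\}$ and $0\not\equiv\tilde w_+\le w_1$, we get $\tilde w_+\in\mathcal S(V)$. Proposition~\ref{prop:sub} provides $\hV$.

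\medskip

{\em Step 3. $L_V$ is essentially self-adjoint.} Let $u=\phi v\in L^2(\Omega)$ solve $(L_V+1)u=0$, that is,
\begin{equation}\label{eq:v}
-\dv(\phi^2\nabla v)+(V_0+\phi^2)v=0 .
\end{equation}
We shall show that the traps force $v/\delta\in L^2(\Omega)$.

Let $F:\Omega\to\Omega$ be the radial map $r\mapsto2(r-\rho)_+$ in each ball $\{r<2\rho\}$, and the identity elsewhere. It maps each cell onto itself, and its local Lipschitz constant is at most $2$. For Lipschitz $\eta$, the gradient of $\eta\circ F$ vanishes wherever $\phi\ne1$. Testing \eqref{eq:v} with $(\eta_Q\circ F)^2v$, we therefore obtain
\begin{equation}\label{eq:cacc}
\int_Q\phi^2|\nabla v|^2\le C_Q\int_{Q^*}v^2 .
\end{equation}

Fix a cell $K$, and denote by $v_E$ the mean of $v$ over $E$. Up to \eqref{eq:cell}, the constants $C$ depend only on $d$. We have $|p'(\rho)|\,|\partial B|=m$, so testing \eqref{eq:v} with $z$ gives
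$$m\,v_A=m\,v_{\partial B}+\int_K(V_0+\phi^2)vz .$$
By the Cauchy--Schwarz inequality, the bound $\int_B\phi^2\le m$, and \eqref{eq:ell},
$$m\,v_A^2\le3m\,v_{\partial B}^2+6\int_K\phi^2v^2 .$$
Radial integration in $B\setminus B^-$ and the trace inequality in $B^-$ yield
$$|v_{\partial B}-v_{\partial B^-}|^2+|v_{\partial B^-}-v_{B^-}|^2\le\frac{C\rho^{2-d}}N\int_B\phi^2|\nabla v|^2 .$$
Since $m=N|B|$, it follows that
$$m\,v_{\partial B}^2\le C\int_B\phi^2v^2+C\rho^2\int_B\phi^2|\nabla v|^2 .$$
Finally, the Poincar\'e inequality gives $q\int_Kv^2\le Cm\,v_A^2+Cq\ell^2\int_K|\nabla v|^2$. Together these estimates show that
\begin{equation}\label{eq:cell}
q\int_Kv^2\le C\int_Ku^2+C\ell^2(1+q)\int_K\phi^2|\nabla v|^2 .
\end{equation}
Sum over the cells of $Q$, and use \eqref{eq:cacc} and \eqref{eq:ell}. We get $q\int_Qv^2\le C\int_{Q^*}u^2$. The sets $Q^*$ have bounded overlap, so $v/\delta\in L^2(\Omega)$.

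Fix $o\in\Omega$, and let $\eta_n:=\min\{1,(n-k(o,\cdot))_+\}\circ F$. By \eqref{eq:cut},
$$\|\eta_nu\|^2\le\int|\nabla\eta_n|^2v^2\le C\int_{\supp\nabla\eta_n}\frac{v^2}{\delta^2}\longrightarrow0\qquad(n\to\infty).$$
Thus $u=0$.
\end{proof}

\begin{corollary}
There is a Riemannian three-manifold $X$ whose Laplacian is essentially self-adjoint on $C_0^\infty(X)$, and a smooth $U\ge0$ on $X$ such that $-\Delta_X+U$ is not essentially self-adjoint.
\end{corollary}

\begin{proof}
For $\Omega=\R^2\setminus\{0\}$ the preceding proof applies with $V_0=0$, $\varepsilon=1/4$ and $w_1=|x|^{-1/2}e^{-|x|}$. Let $X:=\Omega\times(\R/2\pi\mathbb Z)$ with the metric $\mathrm dx^2+\phi^4\mathrm d\theta^2$. On the $j$th Fourier mode, multiplication by $\phi$ transforms $-\Delta_X$ into $L_V+j^2\phi^{-4}$, which is a bounded perturbation of $L_V$. So $-\Delta_X$ is essentially self-adjoint. For $U:=\hV-V$, the zero mode of $-\Delta_X+U$ is $L_{\hV}$.
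\end{proof}

\begin{remark}
By Kato's inequality, $X$ does not have the $L^2$-positivity preserving property of \cite{BMS}. Thus this property, which follows from geodesic completeness \cite{PVV}, does not follow from essential self-adjointness.
\end{remark}

\section{Isolated singularities and nonnegative potentials}\label{sec:point}

The potential constructed in Section~\ref{sec:dom} has deep negative wells. The next theorem shows that the failure of the conjecture does not depend on them.

\begin{theorem}\label{thm:point}
Let $d\ge2$ and $\Omega=\R^d\setminus\{0\}$, and let $\alpha(r)\to\infty$ as $r\to0$. There are $V\le\hV$ in $C^\infty(\Omega)$, both equal to $1$ for $|x|\ge1$, such that:
\begin{enumerate}
\item $L_V\ge1$ and $L_V\ge\frac1{16}|x|^{-2}$; if $d=2,3$, then $V\ge0$;
\item $|V(x)|+|\hV(x)|\le\alpha(|x|)\,|x|^{-2}$ near the origin;
\item $L_V$ is essentially self-adjoint, and $L_{\hV}$ is not.
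\end{enumerate}
\end{theorem}

We use the coordinates \eqref{eq:cyl}. Let $\kappa:=2/3$, and let $0\le\chi\le1$ be smooth and radial, with $\chi=1$ for $|x|\le1/4$ and $\chi=0$ for $|x|\ge1/2$. All the potentials in this section have the form
\begin{equation}\label{eq:form}
V=\chi\,\frac{\kappa^2-(d-2)^2/4}{|x|^2}+1-\chi+\frac{U(t,\theta)}{|x|^2}\,,
\end{equation}
where $U\ge0$ is smooth and vanishes for $t\le4$. Then $P\ge\max\{|x|^2,1/16\}$, so (1) holds. Moreover, $P=\kappa^2+U$ for $t\ge2$.

We call $y$ {\em admissible} if it is a positive solution of $-y_{tt}-\Delta_\theta y+Py=0$ on $\R\times\Sp$ that tends to $0$ uniformly as $t\to-\infty$. The corresponding $u$ then decays exponentially as $|x|\to\infty$, by comparison with the fundamental solution of $-\Delta+1$. Admissible solutions exist: take a limit of normalized Green functions whose poles tend to the origin. By the maximum principle, $m(t):=\max_\theta y(t,\theta)$ is nondecreasing. The spherical mean $\bar y(t)$ is convex and vanishes at $-\infty$, so it is increasing.

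Let $\Sigma_a\subset\Sp$ be the open cap of radius $a$ about a fixed point. For a proper subdomain $\Sigma$ of $\Sp$, let $\lambda(\Sigma)$ and $\psi_\Sigma$ be the principal Dirichlet eigenvalue and eigenfunction of $-\Delta_\theta$, with $\max\psi_\Sigma=1$. Put $\nu(\Sigma):=(\kappa^2+\lambda(\Sigma))^{1/2}$. As $b\to0$, the eigenvalue $\lambda(\Sp\setminus\overline\Sigma_b)$ tends to $1/4$ if $d=2$, and to $0$ if $d\ge3$. So we can fix first a small $b$, and then $a<b$ close to $b$, such that
\begin{equation}\label{eq:exp}
\beta:=\nu(\Sp\setminus\overline\Sigma_b)<1<\gamma_0:=\nu(\Sigma_b)<\gamma:=\nu(\Sigma_a),\qquad\gamma-\gamma_0<1-\beta .
\end{equation}
In the rest of this section, $c$ and $C$ depend only on $d$, $a$ and $b$.

The building block is a wall crossed by a thin tube. Next to the tube lies a large room, which is open only towards the singularity. The larger potential fills the room.

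\begin{lemma}\label{lem:block}
For every $\ell\ge6$ there are $0\le Z\le\widehat Z$ in $C_0^\infty((0,\ell)\times\Sp)$ with the following properties. Let $T\ge4$ and $\tau:=t-T$. Let $y$ be admissible, and put $\mu:=m(T+\ell+1)$.

(i) If $U=Z(\tau,\theta)$ for $-2\le\tau\le\ell+2$, then
$$\|u\|\ge c\,e^{-T}m(T-1)\,e^{(\gamma_0-\beta)\ell}.$$

(ii) If $U=\widehat Z(\tau,\theta)$ for $-2\le\tau\le\ell+2$, then
$$\mu\le Ce^{\gamma\ell}m(T-1),\qquad m(T+\tau)\le C\mu e^{-\gamma_0(\ell-\tau)}\quad(-1\le\tau\le\ell+1).$$
\end{lemma}

\begin{proof}
Let $\Sigma':=\Sigma_{(a+b)/2}$. In the coordinates $(\tau,\theta)$ define
\begin{align*}
\widehat{\mathcal O}&:=(0,\ell)\times(\Sp\setminus\overline\Sigma_a),&
\mathcal O&:=\widehat{\mathcal O}\setminus\big([3,\ell]\times(\Sp\setminus\Sigma_b)\big),\\
\widehat{\mathcal K}&:=[1,\ell-1]\times(\Sp\setminus\Sigma'),&
\mathcal K&:=\big([1,2]\times(\Sp\setminus\Sigma')\big)\cup\big([1,\ell-1]\times\partial\Sigma'\big).
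\end{align*}
Choose smooth $0\le\zeta\le\hat\zeta\le1$, compactly supported in $\mathcal O$ and $\widehat{\mathcal O}$, and equal to $1$ near $\mathcal K$ and $\widehat{\mathcal K}$, respectively. Put $Z:=M\zeta$ and $\widehat Z:=M\hat\zeta$.

We have $y\le\mu$ for $\tau\le\ell+1$. In case (i), testing the equation with $\zeta$ shows that the integral of $y$ over a fixed neighborhood of $\mathcal K$ is $O(\mu/M)$. The same holds for $\widehat{\mathcal K}$ in case (ii). Since $y$ is subharmonic on the cylinder, we can fix $M=M(\ell)$ such that $y\le\mu e^{-\gamma_0\ell}$ on $\mathcal K$ in case (i), and on $\widehat{\mathcal K}\supset\mathcal K$ in case (ii).

In both cases, the maximum principle in $(1,\ell-1)\times\Sigma'$ gives
\begin{equation}\label{eq:tube}
y\le\mu e^{-\gamma_0\ell}+C\mu e^{-\gamma_0(\ell-\tau)}\psi_{\Sigma_b}(\theta)+m(T+1)e^{-\kappa(\tau-1)},
\end{equation}
because each term on the right is a supersolution. Taking $\tau=2$ and using the bound on $\mathcal K$, we get
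$$m(T+1)\le m(T+2)\le C\mu e^{-\gamma_0\ell}+e^{-\kappa}m(T+1).$$
Hence
\begin{equation}\label{eq:trans}
m(T-1)\le m(T+1)\le C\mu e^{-\gamma_0\ell}.
\end{equation}
Also, by the Harnack inequality, $y\ge c\mu$ on $\{\tau=\ell+1\}$.

(i) In the room $(3,\ell+1)\times(\Sp\setminus\overline\Sigma_b)$ we have $U=0$, and therefore
$$y\ge c\mu\,\frac{\sinh\beta(\tau-3)}{\sinh\beta(\ell-2)}\,\psi_{\Sp\setminus\overline\Sigma_b}(\theta).$$
Integration over $4<\tau<5$ gives $\|u\|\ge ce^{-T}\mu e^{-\beta\ell}$. Now use \eqref{eq:trans}.

(ii) In the tube $(-2,\ell+1)\times\Sigma_a$ we have $U=0$, and therefore
$$y\ge c\mu\,\frac{\sinh\gamma(\tau+2)}{\sinh\gamma(\ell+3)}\,\psi_{\Sigma_a}(\theta).$$
At $\tau=-1$ this gives the first inequality. For $1\le\tau\le\ell-1$, the second follows from \eqref{eq:tube}, \eqref{eq:trans} and the bound on $\widehat{\mathcal K}$. For the remaining $\tau$ it follows from the monotonicity of $m$.
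\end{proof}

The next lemma allows us to place a block arbitrarily close to the origin, with a prescribed amplitude at its entrance.

\begin{lemma}\label{lem:radial}
Let $s\ge3$, $0<\varrho\le1$ and $S_0\ge s+1$. There are $T>S_0+2$ and $U_0\in C_0^\infty(\R)$, supported in $[S_0,T-2]$ and with $0\le U_0\le2$, such that the following holds. If $U=U_0(t)$ for $s-1\le t\le T$, then every admissible $y$ satisfies
$$e^{-T}m(T-1)\asymp\varrho\,e^{-s}m(s),\qquad\int_s^{T-1}e^{-2t}m(t)^2\dd t\le Ce^{-2s}m(s)^2,$$
with constants depending only on $d$.
\end{lemma}

\begin{proof}
Let $\Phi''=(\kappa^2+U_0)\Phi$, with $\Phi(s)=1$ and $\Phi'(s)=0$. On $[s,T]$ we have $\Phi(t)\ge\cosh\kappa(t-s)$ and
$$\bar y(t)=\Phi(t)\Big(\bar y(s)+\bar y'(s)\int_s^t\Phi^{-2}\Big).$$
By the Harnack inequality and the gradient estimate, $m\asymp\bar y$ on $[s,T-1]$ and $0\le\bar y'(s)\le Cm(s)$. Thus $e^{-t}m(t)\asymp e^{-s}m(s)\Psi(t)$ on $[s,T-1]$, where $\Psi(t):=e^{s-t}\Phi(t)$.

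For $S\ge S_0$ and $T\ge S+4$, let $U_0=2$ on $[S+1,T-3]$ and $U_0=0$ outside $[S,T-2]$. With $\kappa_1:=(\kappa^2+2)^{1/2}>1$, we have $0\le\Phi'\le\kappa_1\Phi$, and hence
$$\Psi(t)\asymp e^{-(1-\kappa)(t-s)}\ \text{ on }[s,S],\qquad\Psi(t)\asymp\Psi(S)e^{(\kappa_1-1)(t-S)}\ \text{ on }[S,T].$$
It remains to take $S$ large and to define $T$ by
$$(\kappa_1-1)(T-S)-(1-\kappa)(S-s)=\log\varrho .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
We construct $U\le\widehat U$ successively on intervals $[s_n,s_{n+1}]$, starting with $s_1:=3$. The potentials $V$ and $\hV$ are then given by \eqref{eq:form}.

Given $s_n$, choose $\ell_n\ge6$, and let $Z_n\le\widehat Z_n$ be given by Lemma~\ref{lem:block}. Apply Lemma~\ref{lem:radial} with
$$s=s_n,\qquad\varrho=c_0e^{-(\gamma-1)\ell_n},\qquad S_0=S_n,$$
to obtain $T_n$ and $U_0$. Put $s_{n+1}:=T_n+\ell_n+1$, and on $[s_n,s_{n+1}]$ define
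$$U:=U_0(t)+Z_n(t-T_n,\theta),\qquad\widehat U:=U_0(t)+\widehat Z_n(t-T_n,\theta).$$
We now specify the constant $c_0$, then $\ell_n$, and finally $S_n$.

Let $y$ be admissible for $\hV$, and put $a_n:=e^{-s_n}m(s_n)$. The two lemmas give $a_{n+1}\le Cc_0a_n$. Since $\gamma_0>1$, they also give
$$\int_{s_n}^{s_{n+1}}e^{-2t}m(t)^2\dd t\le C(a_n^2+a_{n+1}^2).$$
Fix $c_0\le1$ with $Cc_0\le1/2$. Then $u\in L^2(\Omega)$, so $L_{\hV}$ is not essentially self-adjoint, whatever the choice of $\ell_n$ and $S_n$.

Let $V_n$ be the potential obtained by keeping only the first $n$ stages of $U$. If $y$ is admissible for $V_n$ and $m(0)=1$, then $m(s_n)\ge1$, and the two lemmas give
$$\|u\|\ge c\,c_0\,e^{-s_n}e^{(1-\beta-\gamma+\gamma_0)\ell_n}.$$
By \eqref{eq:exp}, we can choose $\ell_n$, depending only on $n$ and $s_n$, such that $\|u\|\ge n$.

Now let $u$ be any real $L^2$-solution of $L_{V_n}u=0$. It decays exponentially at infinity. For large $t$, its $j$th spherical harmonic component is a combination of the exponentials with rates $\pm(\kappa^2+j(j+d-2))^{1/2}$. For $j\ge1$ the positive rate exceeds $1$, so it is excluded by \eqref{eq:cyl}. Therefore $y=c_ue^{\kappa t}+o(1)$ as $t\to\infty$. By the maximum principle, $y=0$ if $c_u=0$, and $y>0$ if $c_u>0$.

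Thus the orthogonal complement of $L_{V_n}\core$ is either trivial or spanned by a function $u_n$ that corresponds to an admissible solution with $m(0)=1$. By the Harnack inequality, these $u_n$ are locally bounded uniformly in $n$. Since $\|u_n\|\ge n$, we conclude that
\begin{equation}\label{eq:dist}
\dist\big(f,L_{V_n}\core\big)\to0\qquad\forall f\in\core .
\end{equation}

Let $\{f_j\}\subset\core$ be dense in $L^2(\Omega)$. After the $n$th stage, choose $\varphi_{n,j}\in\core$, $j\le n$, such that
$$\|L_{V_n}\varphi_{n,j}-f_j\|\le\dist\big(f_j,L_{V_n}\core\big)+1/n .$$
Take $S_{n+1}$ so large that these functions vanish for $t\ge S_{n+1}$, and that $\alpha(e^{-t})\ge2\max\widehat Z_{n+1}+d^2+4$ for $t\ge S_{n+1}$. The second condition gives (2). The first gives $L_V\varphi_{n,j}=L_{V_n}\varphi_{n,j}$. By \eqref{eq:dist}, $L_V\core$ is dense, so $L_V$ is essentially self-adjoint.
\end{proof}

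\section{The whole space}\label{sec:whole}

In $\R^d$ the only obstruction to essential self-adjointness of a semibounded operator is local, and $L^2_{\loc}$ is the borderline class for $d=4$.

\begin{theorem}\label{thm:four}
Let $V\in L^2_{\loc}(\R^4)$. If $L_V$ is bounded below and essentially self-adjoint, then it is stable.
\end{theorem}

The proof uses a smooth truncation, in the spirit of the theory of capacities \cite{AH}. We truncate relative to a function built from a local positive solution.

\begin{proof}
Adding a constant, we may assume that $L:=L_V\ge1$. By Proposition~\ref{prop:sub}(i), it suffices to show that a function $0\le w\in L^2(\R^4)$ with $Lw\le0$ vanishes.

Let $\mathcal D$ be the space of compactly supported $u\in H^1(\R^4)$ with $Lu\in L^2$. By essential self-adjointness, $\mathcal D$ is contained in the domain of the closure of $L$. By \eqref{eq:ims}, multiplication by a function in $C_0^\infty(\R^4)$ maps this domain into $\mathcal D$, continuously for the graph norm. We claim that
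\begin{equation}\label{eq:test}
\int w\,Lu\dd x\le0\qquad\text{for all }0\le u\in\mathcal D .
\end{equation}
If $u$ is bounded, then $u\in H^2$, its mollifications converge in the graph norm, and \eqref{eq:test} follows.

In general, by a partition of unity, we may assume that $u$ is supported in an open ball $B$ for which $\|V\|_{L^2(B)}$ is smaller than a suitable absolute constant. The operator $\nabla\Delta^{-1}$ maps $L^2(\R^4)$ into $L^4(\R^4)$. So by the contraction principle, the equation
$$b=\nabla\Delta^{-1}\big(V\mathbf 1_B-|b|^2\big)$$
has a solution with small $L^4$-norm. We have $b=\nabla h$ with $h\in H^2_{\loc}\subset W^{1,4}_{\loc}$. By Trudinger's inequality, $e^h\in L^r_{\loc}$ for all $r<\infty$. Thus $g:=1+e^h$ lies in $H^1_{\loc}\cap W^{2,1}_{\loc}$, and in $B$ it satisfies
$$g\ge1,\qquad Lg=V,\qquad\nabla g-bg=-b .$$
For $\varphi\in C_0^\infty(B)$, the vector field $Y=Y(\varphi):=\nabla\varphi-b\varphi$ belongs to $H^1$, and
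$$\dv Y=-L\varphi-b\cdot Y,\qquad\partial_iY_j-\partial_jY_i=b_iY_j-b_jY_i .$$
Hence $\|Y\|_{L^4}\le C\|\nabla Y\|\le C\|L\varphi\|+C\|b\|_{L^4}\|Y\|_{L^4}$. Since $b$ is small,
\begin{equation}\label{eq:Y}
\|Y(\varphi)\|_{L^4}\le C\|L\varphi\| .
\end{equation}

Take nonnegative $\chi,\chi_1\in C_0^\infty(B)$ with $\chi=1$ on $\supp u$ and $\chi_1=1$ near $\supp\chi$, and fix $\varepsilon>0$. Since $u+\varepsilon\chi_1g\in\mathcal D$, there are $\varphi_n\in C_0^\infty(B)$ that converge to it in the graph norm, in $H^1$, and almost everywhere. By \eqref{eq:Y}, $Y(\varphi_n)$ converges in $L^4$.

Let $\Theta\ge0$ be smooth, with $\Theta(s)=0$ for $s\le0$ and $\Theta(s)=s$ for $s\ge\varepsilon/2$. Put $\Theta_0(s):=\Theta(s)-s\Theta'(s)$, $s_n:=\varphi_n/g$, and $\psi_n:=g\,\Theta(s_n)$. Then $0\le\psi_n\le C|\varphi_n|$, and the chain rule gives
\begin{align*}
\nabla\psi_n&=\Theta'(s_n)\nabla\varphi_n+\Theta_0(s_n)\nabla g,\\
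L\psi_n&=\Theta'(s_n)L\varphi_n+\Theta_0(s_n)V-g^{-1}\Theta''(s_n)\,|Y(\varphi_n)+s_nb|^2 .
\end{align*}
The functions $\Theta_0$ and $\Theta''$ are supported in $[0,\varepsilon/2]$, whereas $\lim s_n\ge\varepsilon$ almost everywhere on $\supp\chi$. Since $|Y(\varphi_n)|^2$ converges in $L^2$, dominated convergence shows that $L(\chi\psi_n)\to L(u+\varepsilon\chi g)$ in $L^2$. Each $\chi\psi_n$ is a bounded nonnegative element of $\mathcal D$. So \eqref{eq:test} holds for $u+\varepsilon\chi g$, and the claim follows as $\varepsilon\to0$.

Now let $B_0$ be any ball, and let $0\le\chi\in C_0^\infty(\R^4)$ equal $1$ on $B_0$. For $0\le f\in C_0^\infty(B_0)$ put $v:=L^{-1}f\ge0$. By \eqref{eq:ims} and the Sobolev inequality, $Q_V(v)^{1/2}\le C\|f\|_{L^{4/3}}$. Applying \eqref{eq:test} to $\chi v$, we get
$$\int wf\le\int w\,(2\nabla\chi\cdot\nabla v+v\Delta\chi)\le C\|f\|_{L^{4/3}} .$$
Thus $w\in L^4_{\loc}$ and $Vw\in L^{4/3}_{\loc}$. Mollify the inequality $-\Delta w\le|V|w$, and test it with $\eta^2$ times the mollification of $w$, where $\eta$ is a cutoff function. This shows that $w\in H^1_{\loc}$. Finally, \eqref{eq:cut}, applied to $L_{V-1}$ with $\eta(x/R)$ and $R\to\infty$, gives $w=0$.
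\end{proof}

\begin{theorem}\label{thm:main}
Let $\Omega$ be a domain in $\R^d$. J\"orgens' conjecture holds in $\Omega$ if and only if either $d=1$, or $\Omega=\R^d$ and $d\le4$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:dom} covers the case $d\ge2$, $\Omega\neq\R^d$, and Theorem~\ref{thm:four} covers $\R^4$.

Let $\Omega=\R^d$ with $d\ge5$. For $\alpha(r)=\log(1/r)$, the potentials of Theorem~\ref{thm:point} belong to $L^2_{\loc}(\R^d)$. If $\varphi,\chi\in C_0^\infty(\R^d)$, then $\chi(\cdot/\varepsilon)\varphi\to0$ as $\varepsilon\to0$, both in $H^2$ and boundedly almost everywhere. So each of $L_V$ and $L_{\hV}$ has the same closure on $C_0^\infty(\R^d)$ as on $C_0^\infty(\R^d\setminus\{0\})$, and the conjecture fails.

The remaining cases are known \cite{Ku,Sim}; we include the short arguments. Assume that $L_V\ge0$.

Let $\Omega=\R^2$ or $\R^3$, and let $u\in L^2$ solve $(L_V+1)u=0$. Then $\Delta u\in L^1_{\loc}$, so $u\in L^p_{\loc}$ for $p<3$. Since $2>d/2$, bootstrapping gives $u\in H^2_{\loc}$, and \eqref{eq:cut} gives $u=0$. So here every semibounded operator is essentially self-adjoint.

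Let $d=1$, and let $\phi$ be the sum of two linearly independent positive solutions of $(L_V+1)u=0$. Every solution is then $O(\phi)$. If $w\in\mathcal S(V)$, then $w/\phi$ is a convex function of the variable $\int\phi^{-2}\dd x$, so it has a positive lower bound near one of the endpoints. That endpoint is in the limit circle case, and $L_V$ is not essentially self-adjoint. Now apply Proposition~\ref{prop:sub}(i).
\end{proof}

\section{Hardy-type potentials and criticality}\label{sec:hardy}

In this section $d\ge2$, and $\Omega\neq\R^d$ is a {\em uniform domain}. This means that any $x,y\in\Omega$ are joined in $\Omega$ by a curve of length at most $C|x-y|$, along which the length to the nearer endpoint is at most $C\delta$. Examples are bounded Lipschitz domains, half-spaces, and complements of finite unions of affine subspaces of codimension at least two. We assume that for some $c,C>0$
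\begin{equation}\label{eq:hardy}
|V|\le C\delta^{-2},\qquad L_V\ge c\,\delta^{-2}.
\end{equation}
Then $Q_V(\varphi)\asymp\|\nabla\varphi\|^2+\|\varphi/\delta\|^2$, and $L_V$ is subcritical. Let $G$ be its positive minimal Green function. Fix a nonzero $0\le f\in\core$, and put
$$g:=\int_\Omega G(\cdot,y)f(y)\dd y,\qquad\mathrm d\omega:=\frac{g^2}{\delta^2}\,\mathbf 1_\Omega\dd x .$$
The function $g$ lies in the completion of $\core$ with respect to $Q_V$, so $\omega$ is a finite measure. By the Harnack inequality and interior estimates, $|\nabla g|\le Cg/\delta$.

\begin{definition}
We say that $\partial\Omega$ is {\em $\omega$-polar} if for every ball $B$, compact $K\subset\Omega$ and $\varepsilon>0$, there is a locally Lipschitz $\zeta:\Omega\to[0,1]$ such that $\zeta=1$ on $K$, $\zeta=0$ near $\overline B\cap\partial\Omega$, and $\int|\nabla\zeta|^2\dd\omega<\varepsilon$.
\end{definition}

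For bounded $\Omega$, this says that the operator $-\dv(g^2\delta^{-2}\nabla)$ is critical in $\Omega$.

\begin{theorem}\label{thm:hardy}
Let $\Omega$ be a uniform domain, and assume \eqref{eq:hardy}. The following are equivalent:
\begin{enumerate}
\item $L_V$ is essentially self-adjoint;
\item $\partial\Omega$ is $\omega$-polar;
\item $L_V$ is stable.
\end{enumerate}
\end{theorem}

We use the following known facts. In a uniform domain, quasihyperbolic geodesics are curves of the kind described above, and
\begin{equation}\label{eq:GO}
k(x,y)\le C\log\Big(2+\frac{|x-y|}{\min\{\delta(x),\delta(y)\}}\Big),
\end{equation}
see \cite{GO}. The space $(\Omega,k)$ is Gromov hyperbolic \cite{BHK}. By \eqref{eq:hardy}, the operator $\delta^2L_V$ is adapted to this metric and weakly coercive in the sense of Ancona. So Ancona's inequality (\cite{A1}, \cite[Chapter~V]{A2}) applies. In Euclidean normalization it reads
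\begin{equation}\label{eq:anc}
G(x,y)\le C\,\delta(z)^{d-2}G(x,z)G(z,y),
\end{equation}
whenever $z$ lies on a quasihyperbolic geodesic from $x$ to $y$, at $k$-distance at least $1$ from both.

\begin{lemma}\label{lem:green}
Let $E\subset\Omega$ be bounded. For $x,y\in E$ put $B_x:=B(x,\delta(x)/2)$ and $r(x,y):=|x-y|+\delta(x)$. Then
$$\frac1{|B_x|}\int_{B_x}G(x',y)\dd x'\le C_E\,\frac{g(x)g(y)}{\omega\big(B(x,6r(x,y))\big)}\,.$$
\end{lemma}

\begin{proof}
Let $z$ range over a bounded subset of $\Omega$, and put
$$r_j:=2^j\delta(z),\qquad a_j:=\omega(B(z,r_j)),\qquad\Gamma(z):=g(z)^2\delta(z)^{d-2}.$$
We first show that for some $N$ and $C$,
\begin{equation}\label{eq:carl}
a_j\le C2^{Nj}\Gamma(z)\qquad\forall j\ge0 .
\end{equation}
Let $J$ be the least $j\ge0$ with $r_j\ge1$. By \eqref{eq:GO} and the bound $|\nabla g|\le Cg/\delta$, we have $\Gamma(z)\ge c2^{-NJ}$ for a large $N$. Since $\omega$ is finite, \eqref{eq:carl} holds for $j\ge J$.

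For $j<J$, let $\eta$ be a cutoff function for $B(z,r_j)$ in $B(z,2r_j)$. We have $Q_V(\eta g)=\int|\nabla\eta|^2g^2+\int\eta^2fg$, and $f\le Cg$. So \eqref{eq:hardy} gives
$$a_j\le Cr_j^{-2}\int_{\Omega\cap B(z,2r_j)}g^2\dd x .$$
Split the integral according to whether $\delta<\epsilon r_j$ or not, and use \eqref{eq:GO} in the second part. After enlarging $N$, independently of $\epsilon$, we get
$$a_j\le C\epsilon^2a_{j+1}+C_\epsilon2^{Nj}\Gamma(z).$$
Choose $\epsilon$ with $C\epsilon^2\le2^{-N-1}$. Then \eqref{eq:carl} follows by downward induction.

Next, \eqref{eq:hardy} gives $\int_D\int_DG\le C\int_D\delta^2$ for every bounded measurable $D\subset\Omega$. By local elliptic estimates, it follows that $\int_{B_x}G(x',y)\dd x'\le C\delta(x)^2$ if $k(x,y)\le3$. Together with \eqref{eq:carl}, this proves the lemma for such $x,y$. It also follows that $G(\cdot,z)\le C\delta(z)^{2-d}$ on $\partial B_z$. Since $G(\cdot,z)$ has minimal growth and $g$ is a supersolution,
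\begin{equation}\label{eq:min}
G(x,z)\le C\delta(z)^{2-d}\,g(x)/g(z)\qquad\forall x\in\Omega\setminus B_z .
\end{equation}

Let $k(x,y)>3$. Take the midpoint, with respect to Euclidean length, of a quasihyperbolic geodesic from $x$ to $y$. Moving it along the geodesic by a $k$-distance of at most $1$, we obtain a point $z$ to which \eqref{eq:anc} applies, with $\delta(z)\asymp r(x,y)$ and $|z-x|\le Cr(x,y)$. By \eqref{eq:anc}, \eqref{eq:min} and \eqref{eq:carl},
$$G(x,y)\le C\,\frac{g(x)g(y)}{\Gamma(z)}\le C_E\,\frac{g(x)g(y)}{\omega\big(B(x,6r(x,y))\big)}\,.$$
The Harnack inequality in $B_x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
The implication (3)$\Rightarrow$(1) is trivial.

\medskip

(1)$\Rightarrow$(2). Fix $B$ and $K$; the constants below may depend on them. Let $\chi\in C_0^\infty(\R^d)$ equal $1$ on $3B$. Then $\chi g$ and $L_V(\chi g)$ belong to $L^2(\Omega)$, so by (1), $\chi g$ is a limit of functions $\varphi\in\core$ in the graph norm. This norm dominates the $H^1$-norm. Hence, multiplying by a second cutoff function, we may keep the supports of all $\varphi$ in a fixed ball. So we can choose $\varphi$ such that
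$$h:=|L_V(\chi g-\varphi)|$$
is supported in that ball and $\|h\|$ is as small as we please. Note that $h$ is locally bounded in $\Omega$, and that $|\chi g-\varphi|\le\int G(\cdot,y)h(y)\dd y$.

Let $\delta_0:=\min_K\delta$ and $\mathcal N:=\{x\in\Omega\cap2B\mid\delta(x)<\sigma\}$. Take $\sigma<\delta_0/2$ so small that $\chi=1$ and $\varphi=0$ on $B_x$ for all $x\in\mathcal N$. Put $\xi:=h\delta/g$, so that
$$\|\xi\|_{L^2(\omega)}=\|h\|,\qquad gh\dd x=\xi\delta\dd\omega .$$
Let $x\in\mathcal N$ and $r_j:=2^j\delta(x)$. Average the inequality $g\le\int G(\cdot,y)h(y)\dd y$ over $B_x$, and use Lemma~\ref{lem:green} together with $\delta(y)\le r(x,y)$. We obtain
\begin{equation}\label{eq:riesz}
1\le C\sum_{j\ge0,\ r_j\le R}\ \frac{r_j}{\omega(B(x,3r_j))}\int_{B(x,r_j)}\xi\dd\omega,
\end{equation}
where $C$ and $R$ do not depend on $x$ or $\varphi$.

Let $\mathcal M$ be the centered maximal operator with respect to $\omega$. By the Besicovitch covering theorem, it is bounded on $L^2(\omega)$. If $|x'-x|<r_j$, then
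$$B(x,r_j)\subset B(x',2r_j)\subset B(x,3r_j),$$
so the $j$th term of \eqref{eq:riesz} is at most $r_j\mathcal M\xi(x')$.

Consider a rectifiable curve $\gamma$ in $\Omega$ from $x$ to $K$. If $r_j\le\delta_0/2$, then $\gamma$ has length at least $r_j/2$ in the annulus $\{r_j/2<|x'-x|<r_j\}$, and these annuli are disjoint. The number of remaining indices is bounded, and for each of them $\gamma$ has length at least $\delta_0/2\ge cr_j$ in $B(x,r_j)$. Therefore
$$\int_\gamma\mathcal M\xi\dd s\ge c_1>0,$$
with $c_1$ independent of $x$, $\gamma$ and $\varphi$. Define
$$\zeta(x'):=\min\Big\{1,\ c_1^{-1}\inf_\gamma\int_\gamma\mathcal M\xi\dd s\Big\},$$
where now $\gamma$ runs over the rectifiable curves in $\Omega$ from $\mathcal N$ to $x'$. The function $\mathcal M\xi$ is Borel and locally bounded in $\Omega$. So $\zeta$ is locally Lipschitz, and $|\nabla\zeta|\le c_1^{-1}\mathcal M\xi$ almost everywhere. We have $\zeta=0$ on $\mathcal N$, $\zeta=1$ on $K$, and $\int|\nabla\zeta|^2\dd\omega\le C\|h\|^2$. This proves (2).

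\medskip

(2)$\Rightarrow$(3). Suppose that $w\in\mathcal S(V)$, and put $\delta_1:=\min\{\delta,1\}$. The Caccioppoli inequality on balls of radius comparable to $\delta_1$ gives $\|\delta_1\nabla w\|\le C\|w\|$.

Choose $0\le f_1\in\core$ with $\int f_1w>0$, and let $v:=(L_V+1)^{-1}f_1$. Then $0<v\le Cg$ by the maximum principle, $|\nabla v|\le Cv/\delta_1$ by interior estimates, and $v/\delta_1\in L^2(\Omega)$ by \eqref{eq:hardy}.

Let $\eta\ge0$ be Lipschitz with compact support in $\Omega$, with $\eta=1$ on $\supp f_1$. Test the inequality for $w$ with $\eta v$, and the equation for $v$ with $\eta w$. This gives
$$\int f_1w\le\int\nabla\eta\cdot(w\nabla v-v\nabla w)\le C\|w\|\,\Big\|\frac v{\delta_1}\nabla\eta\Big\| .$$
Take $\eta=\chi(\cdot/R)\,\zeta$, where $0\le\chi\le1$ is a smooth function supported in $B(0,1)$ and equal to $1$ near $0$, and $\zeta$ is given by (2) for $B(0,R)$ and $K=\supp f_1$. Then
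$$\Big\|\frac v{\delta_1}\nabla\eta\Big\|\le\frac CR+C_R\Big(\int|\nabla\zeta|^2\dd\omega\Big)^{1/2}.$$
Choosing first $R$ and then $\zeta$, we make the right-hand side arbitrarily small, which contradicts $\int f_1w>0$. So $\mathcal S(V)=\emptyset$, and $L_V$ is stable by Proposition~\ref{prop:sub}.
\end{proof}

\begin{remark}
Let $\Omega=\R^d\setminus\{0\}$ and $V=(\nu^2-(d-2)^2/4)|x|^{-2}$ with $\nu>0$. Then $\mathrm d\omega\asymp|x|^{2\nu-d}\dd x$ near the origin, and condition (2) becomes the classical condition $\nu\ge1$; see \cite[Chapter~X]{RS}.
\end{remark}

\begin{remark}
The equivalence of (1) and (3) also holds if \eqref{eq:hardy} is replaced by
$$|V|\le C\delta_1^{-2},\qquad L_V+\lambda\ge c\,\delta_1^{-2}\quad\text{for some }\lambda,$$
where $\delta_1=\min\{\delta,1\}$. Indeed, consider the potential that equals $V+A$ on $\{\delta<2\}$ and $A\delta^{-2}$ elsewhere. It is a bounded perturbation of $V$, and by the IMS formula it satisfies \eqref{eq:hardy} for large $A$.

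The potential $V$ of Theorem~\ref{thm:point} is defined on a uniform domain and satisfies the second of the displayed conditions. It violates the first only by the factor $\alpha$, which may tend to infinity arbitrarily slowly. So the inverse-square bound is optimal.
\end{remark}

\end{document}
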